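\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Kor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}_{m}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\DM}{DM^{\mathit{eff}}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\colim}{colim}

\title{The cancellation of projective modules of arbitrary rank over smooth affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study projective modules of arbitrary rank over a smooth affine algebra $R$ of dimension $d$ over an algebraically closed field of characteristic $0$. Let $r \geq 2$ and assume that the motivic cohomology groups $H^{p,q}(Spec(R),\Z/\ell)$ vanish for $r<q<d$, $p \geq q+r$ and all primes $\ell<q$. We prove that every projective $R$-module of rank $\geq r$ is then cancellative, and that it has a free summand of rank $1$ if and only if its top Chern class vanishes. This applies to all ranks $\geq d/2$ if the Bloch-Ogus spectral sequences degenerate. We also prove that a morphism of smooth affine varieties which is an isomorphism on motivic cohomology induces a bijection on vector bundles of every rank.
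\end{abstract}

\tableofcontents

\section{Introduction}

Let $P$ be a finitely generated projective module over a commutative ring $R$. It is called cancellative if it is isomorphic to every module $Q$ with $P \oplus R^{n} \cong Q \oplus R^{n}$ for some $n$. If $\cV_{r}(R)$ denotes the set of isomorphism classes of projective modules of rank $r$, then the cancellation problem asks for the fibers of the map
\[
\phi_{r}: \cV_{r}(R) \rightarrow K_{0}(R), \quad P \mapsto [P].
\]
The closely related splitting problem asks when $P$ is of the form $Q \oplus R$.

Now let $R$ be a smooth affine domain of dimension $d$ over an algebraically closed field $k$ and let $X = Spec(R)$. Suslin proved in \cite{Su} that projective modules of rank $\geq d$ are cancellative. He also observed that the non-free stably free modules known to him all had rank $\leq (d-1)/2$ (cp. the introduction of \cite{FRS}). This is the bound predicted by topology, since a complex affine variety of dimension $d$ has the homotopy type of a $d$-dimensional CW-complex. However, Mohan Kumar constructed non-free stably free modules of rank $d-2$ whenever $d-2$ is prime (cp. \cite{MK}). After the work in \cite{FRS} and \cite{AF}, cancellation in rank $d-1$ was established by Fasel in \cite{F} for $d! \in k^{\times}$. Murthy's conjecture, that the top Chern class is the only obstruction to splitting in rank $d-1$, was proven in characteristic $0$ by Asok, Bachmann and Hopkins in \cite{ABH1}.

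In lower ranks the answer must depend on $X$, and one looks for cohomological criteria. For $d=4$, Syed proved that stably free modules of rank $2$ are free if and only if a Hermitian $K$-theory group vanishes. He deduced that all projective modules are free if the Chow groups of positive codimension and $H^{2}(X,\mathbf{I}^{3})$ vanish (cp. \cite[Theorem 3.19 and Corollary 3.21]{Sy}). Splitting criteria in rank $d-2$ are studied in \cite{LY}. For even cellular complex affine varieties, a bijection between algebraic and topological vector bundles is announced in \cite{ABH2}. To our knowledge, no explicit criterion has been available for arbitrary $X$ and arbitrary rank $r$. The usual obstruction theory involves $d-r+1$ homotopy sheaves of $\A^{r+1}\setminus 0$, and only the first few of these have been computed.

In this paper we give such a criterion. For the rest of the introduction we assume $char(k)=0$. Our main result is the following (cp. Theorem \ref{main}):

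\medskip\noindent
\textbf{Theorem.} Let $r \geq 2$. Assume that $H^{p,q}(X,\Z/\ell)=0$ whenever $r<q<d$, $p \geq q+r$ and $\ell<q$ is prime. Then every projective $R$-module $P$ of rank $n \geq r$ is cancellative, and $P$ has a free summand of rank $1$ if and only if $c_{n}(P)=0$ in $CH^{n}(X)$.

\medskip
Since motivic cohomology vanishes for $p>2q$, the hypothesis concerns finitely many groups. For $r \geq d-1$ it is empty, and we recover the theorems of Fasel and of Asok, Bachmann and Hopkins in characteristic $0$. For $r \geq d/2$ all the groups lie in degrees $p>d$, where \'etale cohomology vanishes. Hence Suslin's bound can fail only because of differentials in the coniveau spectral sequence (cp. Corollary \ref{half}):

\medskip\noindent
\textbf{Corollary.} Assume that the Bloch-Ogus spectral sequence of $X$ with coefficients in $\Z/\ell$ degenerates at the second page for all primes $\ell \leq d-2$. Then all projective $R$-modules of rank $\geq d/2$ are cancellative.

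\medskip
The theorem is deduced from a classification which holds under a weaker hypothesis, and hence also in cases where cancellation fails (cp. Theorem \ref{class}):

\medskip\noindent
\textbf{Theorem.} Let $r \geq 2$. Assume that $H^{p,q}(X,\Z/\ell)=0$ whenever $\ell$ is prime, $r+\ell \leq q<d$ and $p \geq q+r$. Then a class $\xi \in K_{0}(R)$ of rank $r$ lies in the image of $\phi_{r}$ if and only if $c_{j}(\xi)=0$ for all $j>r$. In this case $\phi_{r}^{-1}(\xi)$ is in bijection with the cokernel of
\[
K_{1}(R) \rightarrow \bigoplus_{j>r} H^{2j-1,j}(X,\Z), \quad u \mapsto \Big(\sum_{i=1}^{j} c_{j-i}(\xi)\,c_{i}(u)\Big)_{j>r}.
\]

\medskip
Cokernels of this kind were used by Du in ranks $d$ and $d-1$ (cp. \cite{Du}). Finally, our method gives a comparison theorem which needs no vanishing hypothesis (cp. Theorem \ref{whitehead}):

\medskip\noindent
\textbf{Theorem.} A morphism of smooth affine $k$-varieties which induces an isomorphism on integral motivic cohomology induces a bijection on isomorphism classes of vector bundles of every rank. In particular, all vector bundles on a stably $\A^{1}$-contractible smooth affine variety are trivial.

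\medskip
The last assertion was obtained for fourfolds in \cite[Remark 3.22]{Sy}, in connection with the generalized Serre question on topologically contractible varieties. We do not decide that question itself (see Remark \ref{serre}). All our results are proven over fields of characteristic $0$ and finite cohomological dimension. We do not treat positive characteristic.

The proofs avoid computing higher homotopy sheaves. Once Chern classes have been taken into account, the difference between $BGL_{n-1}$ and $BGL_{n}$ is the fiber $W_{n}$ of the canonical map $\A^{n}\setminus 0 \rightarrow K(\Z(n),2n-1)$. We show that, as far as sections over a fixed variety are concerned, $W_{n}$ is built out of the spaces $K(\Z/\ell(q),p)$ with $q \geq n-1+\ell$ and $p \geq q+n-1$. The main inputs are the $\mathbb{P}^{1}$-suspension theorem of \cite{ABH1}, Levine's work on the slice tower and Voevodsky's description of the motives of Eilenberg-MacLane spaces. The rational triviality of $W_{n}$ is due to \cite{AFH}. Resolving a space by iterated fibers of Hurewicz-type maps is the classical method of Cartan and Serre, and related motivic resolutions are described in \cite{ABH2}. The use of \'etale cohomological dimension to remove obstructions of high weight goes back to \cite{FRS} and \cite{AF}.

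The paper is organized as follows. Section \ref{2.1} treats Chern classes on $K_{1}$ and Section \ref{2.2} fixes our conventions on motivic homotopy theory. In Sections \ref{2.3} and \ref{2.4} we study slices of $S^{1}$-spectra. In Section \ref{3.1} we introduce admissible spaces and show that $W_{n}$ is one of them. Sections of fibrations with admissible fibers are studied in Section \ref{3.2}. The classification theorem is proven in Section \ref{3.3} and the remaining main results in Section \ref{3.4}.

\section{Preliminaries}\label{2}

Throughout, $k$ is a field of characteristic $0$ and of finite cohomological dimension $c.d.(k)$; in particular, $k$ is not formally real. We fix a smooth connected affine $k$-scheme $X=Spec(R)$ of dimension $d$ and put
\[
\delta = d + c.d.(k).
\]
Projective modules are finitely generated and $\ell$ always denotes a prime.

\subsection{Motivic cohomology and Chern classes}\label{2.1}

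\begin{Lem}\label{etale}
\begin{itemize}
\item[(a)] Let $Y$ be a smooth variety over a field $F$ of characteristic $0$. If $q \geq \dim(Y)+c.d.(F)$, then $H^{p,q}(Y,\Z/\ell) \cong H^{p}_{\acute{e}t}(Y,\mu_{\ell}^{\otimes q})$ for all $p$.
\item[(b)] Let $p>\delta$. Then $H^{p,q}(X,\Z/\ell)=0$ if $q \geq \delta$, or if the Bloch-Ogus spectral sequence of $X$ with coefficients in $\mu_{\ell}^{\otimes q}$ degenerates at the second page.
\end{itemize}
\end{Lem}

\begin{proof}
Let $\epsilon$ be the map from the \'etale to the Zariski site. The norm residue theorem gives $\Z/\ell(q) \simeq \tau_{\leq q}R\epsilon_{*}\mu_{\ell}^{\otimes q}$ (cp. \cite{HW}). The sheaves $\mathcal{H}^{j}=R^{j}\epsilon_{*}\mu_{\ell}^{\otimes q}$ inject into their generic stalks by \cite{BO}, so they vanish on $Y$ for $j>\dim(Y)+c.d.(F)$. This proves (a). The \'etale cohomology of the affine scheme $X$ vanishes above degree $\delta$, which gives the first case of (b). In the second case $H^{i}(X,\mathcal{H}^{j})=0$ for $i+j>\delta$, and we conclude by the hypercohomology spectral sequence.
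\end{proof}

The universal Chern classes $BGL \rightarrow K(\Z(j),2j)$ induce maps $c_{j}: K_{i}(R) \rightarrow H^{2j-i,j}(X,\Z)$. For $\xi \in K_{0}(R)$ we define the homomorphism
\[
\Delta^{r}_{\xi}: K_{1}(R) \rightarrow \bigoplus_{j>r} H^{2j-1,j}(X,\Z), \quad u \mapsto \Big(\sum_{i=1}^{j} c_{j-i}(\xi)\,c_{i}(u)\Big)_{j>r}.
\]
The summands with $j>d+1$ are zero. Let $gr^{j}K_{0}(R)$ be the graded pieces of the filtration by codimension of support. The natural surjection $CH^{j}(X) \rightarrow gr^{j}K_{0}(R)$, followed by $c_{j}$, is multiplication by $(-1)^{j-1}(j-1)!$ (cp. \cite[Example 15.3.6]{Fu}).

\begin{Lem}\label{chern}
Let $r \geq 2$ and assume that $H^{2j-1,j}(X,\Z/\ell)=0$ for all $j>r$ and $\ell<j$. Then $c_{j}$ is injective on $gr^{j}K_{0}(R)$ for $j>r$, and $\Delta^{r}_{\xi}$ is surjective for every $\xi$.
\end{Lem}

\begin{proof}
Let $j>r$. By the coefficient sequences, multiplication by $(j-1)!$ is surjective on $H^{2j-1,j}(X,\Z)$ and injective on $CH^{j}(X)$. This gives the first assertion and shows that $CH^{j}(X) \cong gr^{j}K_{0}(R)$. So, from the second page on, no non-zero differential of the Brown-Gersten-Quillen spectral sequence ends in a term $H^{j}(X,\mathbf{K}_{j})=CH^{j}(X)$ with $j>r$.

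All differentials starting at $H^{j-1}(X,\mathbf{K}_{j}) \cong H^{2j-1,j}(X,\Z)$ end in such terms. Hence every $x$ in this group is represented by a class $u$ in $K_{1}$ with supports in a closed subset $Z$ of pure codimension $j-1$. Its Chern classes with supports lie in $H^{2i-1,i}_{Z}(X,\Z)=CH^{i-j+1}(Z,1)$. This group is zero for $i<j$, and for $i=j$ it embeds into $\bigoplus k(z)^{\times}$, where $z$ runs over the generic points of $Z$.

Near such a point, $u$ is the product of a unit and the Koszul class of $j-1$ equations. It is thus pulled back from the generator of $K_{1}$ of $\G \wedge \A^{j-1}/(\A^{j-1}\setminus 0)$, which corresponds under suspension to the class of the origin of $\A^{j}$. The $j$-th Chern class of this generator is $\pm(j-1)!$ times the canonical class. Therefore $c_{i}(u)=0$ for $i<j$ and $c_{j}(u)=\pm(j-1)!\,x$.

It follows that the image of $\Delta^{r}_{\xi}$ contains an element with any prescribed $j$-th component whose earlier components vanish. Surjectivity follows by descending induction on $j$.
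\end{proof}

\subsection{Motivic homotopy theory}\label{2.2}

We work with $\infty$-categories. A \emph{space} is an $\A^{1}$-invariant Nisnevich sheaf of $\infty$-groupoids on $Sm_{k}$, and schemes are tacitly replaced by their $\A^{1}$-localizations (cp. \cite{MV}). A \emph{spectrum} is an object of the category $\cS$ of $\A^{1}$-invariant Nisnevich sheaves of $S^{1}$-spectra. We write $\Sigma^{\infty}$ for the reduced suspension spectrum functor from pointed spaces to $\cS$ and $\Omega^{\infty}$ for its right adjoint. An object is $c$-connective if its homotopy sheaves vanish in degrees $<c$. A spectrum $E$ is torsion if $E \otimes \Q=0$.

We use the following standard facts (cp. \cite{Mo1}, \cite[Corollary 5.43 and Theorem 6.61]{Mo2} and \cite{MV}).

\begin{itemize}
\item[(M1)] The $\A^{1}$-localization of a $c$-connective sheaf of spectra is $c$-connective. The $c$-connective spectra are generated under colimits and extensions by the objects $\Sigma^{c}\Sigma^{\infty}Y_{+}$ with $Y \in Sm_{k}$, and connectivities add under smash products. The $\G$-loop functor $\Omega_{\G}$ preserves colimits and $c$-connective spectra. A spectrum which is $c$-connective for all $c$ is zero.
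\item[(M2)] The homotopy sheaves of a spectrum inject into their generic stalks, and their Zariski and Nisnevich cohomology groups agree. In particular, if $E$ is $1$-connective, then every section of $\Omega^{\infty}E$ is Zariski locally nullhomotopic.
\item[(M3)] If $W$ is an $n$-connective pointed space with $n \geq 2$, then the fiber of $W \rightarrow \Omega^{\infty}\Sigma^{\infty}W$ is $(2n-1)$-connective.
\item[(M4)] An $n$-connective sheaf of $\infty$-groupoids or spectra on the small Nisnevich site of $Y \in Sm_{k}$ has $(n-\dim Y)$-connective global sections.
\end{itemize}

For $Y \in Sm_{k}$, let $\cS(Y)$ be the category of $\A^{1}$-invariant Nisnevich sheaves of spectra on the big site $Sm_{k}/Y$. Restriction along any morphism of smooth schemes commutes with limits, colimits, smash products, $\Omega_{\G}$ and $\A^{1}$-localization. We denote the restriction to $Y$ of an object $E$ by $E|_{Y}$. A \emph{form} of a space or spectrum $E$ over $X$ is a sheaf on $Sm_{k}/X$ which is Zariski locally on $X$ equivalent to $E|_{X}$.

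Let $SH$ be the $\mathbb{P}^{1}$-stable category and $\DM$ the category of effective motives over $k$. There are adjunctions
\[
\sigma^{\infty}: \cS \rightleftarrows SH: \omega^{\infty}, \qquad M: \cS \rightleftarrows \DM: U.
\]
All four functors preserve colimits and the left adjoints are symmetric monoidal. The functor $U$ forgets transfers; it is conservative and $t$-exact. By \cite{RO} and Voevodsky's cancellation theorem, $UM(E) \simeq \omega^{\infty}(\sigma^{\infty}E \wedge H\Z)$. We have $K(\Z(q),p)=\Omega^{\infty}U(\Z(q)[p])$.

\subsection{The slice filtration}\label{2.3}

A spectrum is \emph{$q$-effective} if it lies in the localizing subcategory generated by all objects $\G^{\wedge q} \wedge E$. We write $f_{q}E \rightarrow E$ for the $q$-effective cover, whose cofiber is killed by $\Omega^{q}_{\G}$, and $s_{q}E=f_{q}E/f_{q+1}E$ for the slices. These functors preserve colimits. We use the same notation in $\DM$ and in $\cS(Y)$, as well as for the usual slice filtration of $SH$. The functors $f_{q}$ commute with restriction.

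By Levine's work, $\omega^{\infty}f_{q} \simeq f_{q}\omega^{\infty}$ and $\Omega_{\G}f_{q+1} \simeq f_{q}\Omega_{\G}$ (cp. \cite{L1} and \cite[Section 2]{L2}). By \cite{V1}, the zero slice of the sphere in $SH$ is $H\Z$. Hence $U$ also commutes with $f_{q}$. Moreover, slices in $SH$ are $H\Z$-modules (cp. \cite{Pe}).

\begin{Lem}\label{conn}
If a spectrum $E$ is $c$-connective, then $f_{q}E$ lies in the subcategory generated under colimits and extensions by the objects $\Sigma^{c}\G^{\wedge q} \wedge \Sigma^{\infty}Y_{+}$. In particular, $f_{q}E$, $s_{q}E$ and $E/f_{q}E$ are $c$-connective. The same holds in $\DM$.
\end{Lem}

\begin{proof}
Put $E_{0}=E$ and let $E_{n+1}$ be the cofiber of the counit $\G^{\wedge q} \wedge \Omega^{q}_{\G}E_{n} \rightarrow E_{n}$. By (M1), each $E_{n}$ is $c$-connective and the source of each counit lies in the given subcategory. Hence so does the fiber of $E \rightarrow \colim E_{n}$. The counits become split epimorphisms after applying $\Omega^{q}_{\G}$, so this functor kills $\colim E_{n}$. Thus the fiber is $f_{q}E$.
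\end{proof}

Let $O(S^{p,q})$ be the smallest class of pointed spaces which contains all $S^{p-q} \wedge \G^{\wedge q} \wedge Y_{+}$ and is closed under colimits and cofiber extensions. The suspension spectrum of such a space is $q$-effective and $(p-q)$-connective. The following is \cite[Theorem 1]{ABH1}.

\begin{Thm}[Asok-Bachmann-Hopkins]\label{abh}
If $T \in O(S^{p,q})$ with $p-q \geq 2$ and $q \geq 2$, then the fiber of $T \rightarrow \Omega_{\mathbb{P}^{1}}(\mathbb{P}^{1} \wedge T)$ lies in $O(S^{a,2q})$, where $a=\min(2p-1,p+2q-1)$.
\end{Thm}

\begin{Lem}\label{hur}
Let $E$ be a $q$-effective spectrum with $q \geq 2$.
\begin{itemize}
\item[(a)] The fiber of $E \rightarrow \omega^{\infty}\sigma^{\infty}E$ is $2q$-effective. It is $(c+1)$-connective if $E$ is $c$-connective.
\item[(b)] The fiber of $E \rightarrow UM(E)$ is $(q+1)$-effective.
\end{itemize}
\end{Lem}

\begin{proof}
We first prove the assertions of (a) for the fiber $C(E)$ of $E \rightarrow \Omega_{\G}(\G \wedge E)$. Since $C$ preserves colimits, Lemma \ref{conn} reduces us to $c=0$ and $E=\Sigma^{\infty}T$ with $T=\G^{\wedge q} \wedge Y_{+}$. Let $C_{m}$ be the fiber in Theorem \ref{abh} for the space $S^{m} \wedge T$. For $m \geq q$ it lies in $O(S^{m+3q-1,2q})$. Passing from prespectra to spectra commutes with fibers and with $\Omega_{\mathbb{P}^{1}}$, so $C(E) \simeq \colim_{m}\Sigma^{-m}\Sigma^{\infty}C_{m}$. This spectrum is $2q$-effective and $(q-1)$-connective, as required.

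Now $\omega^{\infty}\sigma^{\infty}E=\colim_{i}\Omega^{i}_{\G}(\G^{\wedge i} \wedge E)$. The fiber of the $i$-th transition map is $\Omega^{i}_{\G}C(\G^{\wedge i} \wedge E)$. It is $(2q+i)$-effective, and it is $(c+1)$-connective if $E$ is $c$-connective. This proves (a). The fiber of $\sigma^{\infty}E \rightarrow \sigma^{\infty}E \wedge H\Z$ is $(q+1)$-effective, because $H\Z$ is the zero slice of the sphere. Applying $\omega^{\infty}$ and using (a), we obtain (b).
\end{proof}

By a \emph{reduction} we mean one of the functors
\[
E \mapsto E \otimes \Q, \qquad E \mapsto E/f_{q}E, \qquad E \mapsto (E/f_{q}E) \otimes \Z_{(\ell)}
\]
on $\cS$ or on $\DM$. A reduction $L$ preserves colimits and $c$-connective objects, and it satisfies $L(E \wedge E') \simeq L(LE \wedge E')$.

\begin{Lem}\label{detect}
Let $L$ be a reduction and let $E$ be a $2$-effective spectrum which is bounded below. If $LM(E)=0$, then $LE=0$.
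\end{Lem}

\begin{proof}
Suppose first that $L$ is rationalization. As $k$ is not formally real, the rational sphere in $SH$ is $H\Q$ (cp. \cite[Sections 16.1 and 16.2]{CD}). Hence $\sigma^{\infty}(E \otimes \Q)=0$. By Lemma \ref{hur}(a), $E \otimes \Q$ is then $c$-connective for all $c$.

In the other cases we may, after localizing at $\ell$ if necessary, assume that $M(E)$ is $q$-effective. Then so is $UM(E)$. If $E$ is $a$-effective with $2 \leq a<q$, then Lemma \ref{hur}(b) shows that it is $(a+1)$-effective. So $E$ is $q$-effective.
\end{proof}

The next lemma will allow us to cut off the slice tower after finitely many steps.

\begin{Lem}\label{small}
Let $E$ be an $n$-effective and $c$-connective torsion spectrum with $n \geq 2$. Let $F$ be a finitely generated field extension of $k$ with $c.d.(F) \leq e$. Then $\pi_{i}E(F)=0$ for $i<c+n-e-1$.
\end{Lem}

\begin{proof}
The group $\pi_{i+1}(E/\ell)(F)$ surjects onto the $\ell$-torsion of $\pi_{i}E(F)$. It therefore suffices to show, for every $n$-effective and $c$-connective spectrum $E$, torsion or not, that
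\begin{equation}\label{star}
\pi_{i}(E/\ell)(F)=0 \quad \text{for } i<c+n-e.
\end{equation}
We may assume $n>e$. Property (\ref{star}) is stable under colimits and extensions.

First let $E=U(N)$ for an $n$-effective and $c$-connective motive $N$. By resolution of singularities and the Gysin triangle, the motive of a smooth variety is an iterated extension of motives $M(Z)(a)[a]$ with $Z$ smooth projective and $a \geq 0$. By Lemma \ref{conn} we may thus assume that $c=0$ and $N=M(Z)(j)[j]$, where $j \geq n$ and $Z$ is smooth projective of dimension $m$. Duality and Lemma \ref{etale}(a) give
\[
\pi_{i}(E/\ell)(F) \cong H^{2m+j-i,m+j}(Z_{F},\Z/\ell) \cong H^{2m+j-i}_{\acute{e}t}(Z_{F},\mu_{\ell}^{\otimes (m+j)}),
\]
and this group vanishes for $j-i>e$.

Next let $E=\omega^{\infty}\sigma^{\infty}E_{0}$, where $E_{0}$ is $n$-effective and $c$-connective. Again we may assume that $c=0$ and $E_{0}=\G^{\wedge n} \wedge \Sigma^{\infty}Y_{+}$. The slices of $E$ are $n$-effective and connective, and they lie in the image of $U$. So they satisfy (\ref{star}). The object $\sigma^{\infty}E_{0}/\ell$ is a finite spectrum, so Levine's convergence theorem \cite[Theorem 4]{L2} says that $\pi_{i}(f_{j}E/\ell)(F) \rightarrow \pi_{i}(E/\ell)(F)$ is zero for large $j$. Hence $\pi_{i}(E/\ell)(F)$ has a finite filtration by subquotients of the groups $\pi_{i}(s_{j}E/\ell)(F)$, and (\ref{star}) follows.

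In general we fix $i$ and use descending induction on $c$, the case $c>i$ being trivial. By Lemma \ref{hur}(a), the induction hypothesis applies to the fiber of $E \rightarrow \omega^{\infty}\sigma^{\infty}E$, and the previous paragraph applies to the target.
\end{proof}

\subsection{Motives of Eilenberg-MacLane spaces}\label{2.4}

We call $N \in \DM$ \emph{Tate in weights $<m$} if for each $q<m$ there is a complex $A$ of abelian groups with $s_{q}N \simeq \Z(q) \otimes A$. We call $N$ \emph{Tate} if this holds for all $m$. Since $A \mapsto \Z(q) \otimes A$ is fully faithful and preserves colimits, these conditions define localizing subcategories. Filtering both factors by their slices, we obtain:

\begin{itemize}
\item[(T)] If $N$ is Tate in weights $<m$ and $N'$ is Tate and $b$-effective, then $N \otimes N'$ is Tate in weights $<m+b$.
\end{itemize}

The following result is contained in \cite[Theorems 2.76 and 3.25, Corollary 3.28]{V2}; see also \cite[Section 3.2]{HKO} for the passage to smooth schemes. The summands are the geometric symmetric powers of $\Lambda(q)[p]$.

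\begin{Thm}[Voevodsky]\label{voe}
Let $p \geq 2q>0$ and let $\Lambda$ be $\Q$ or $\Z/\ell$. Then
\[
M(\Sigma^{\infty}K(\Z(q),p)) \otimes \Lambda \simeq \bigoplus_{m \geq 1} S^{m}_{p},
\]
where $S^{1}_{p}=\Lambda(q)[p]$ and every $S^{m}_{p}$ is a direct sum of motives $\Lambda(b)[a]$. If $m!$ is invertible in $\Lambda$, then $S^{m}_{p}$ is a direct summand of $\Lambda(mq)[mp]$. If $\Lambda=\Z/\ell$ and $m \geq \ell$, then only weights $b \geq q+\ell-1$ occur in $S^{m}_{p}$.
\end{Thm}

\begin{Kor}\label{Qq}
For $q \geq 1$, the fiber $Q_{q}$ of the counit $MU(\Z(q)) \rightarrow \Z(q)$ is torsion and Tate, and $Q_{q} \otimes \Z_{(\ell)}$ is $(q+\ell-1)$-effective.
\end{Kor}

\begin{proof}
We have $U(\Z(q)) \simeq \colim_{p}\Sigma^{-p}\Sigma^{\infty}K(\Z(q),p)$. The counit $\bigoplus_{m} S^{m}_{p} \rightarrow \Lambda(q)[p]$ is split by the canonical map from the sphere, and it vanishes on the $(q+1)$-effective summands with $m \geq 2$. Hence
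\[
Q_{q} \otimes \Lambda \simeq \colim_{p}\bigoplus_{m \geq 2}S^{m}_{p}[-p].
\]
The summands for which $m!$ is invertible are $(p-2q)$-connective, and this bound tends to infinity with $p$. Thus $Q_{q} \otimes \Q=0$, while $Q_{q}/\ell$ is Tate and $(q+\ell-1)$-effective. The assertions follow, because the torsion object $Q_{q}$ is the direct sum of its localizations $Q_{q} \otimes \Z_{(\ell)} \simeq \colim_{n}(Q_{q}/\ell^{n})[-1]$.
\end{proof}

For a complex $A$ of abelian groups we put $\Phi_{q}(A)=U(\Z(q) \otimes A)$.

\begin{Lem}\label{ff}
Let $q \geq 2$. For every connected $Y \in Sm_{k}$, the functor $D(\Z) \rightarrow \cS(Y)$, $A \mapsto \Phi_{q}(A)|_{Y}$, is fully faithful. Every form of $\Phi_{q}(A)$ over $X$ is equivalent to $\Phi_{q}(A)|_{X}$.
\end{Lem}

\begin{proof}
The functor preserves colimits, so it suffices to compute the spectrum of maps from $\Sigma^{\infty}Y_{+} \wedge \Phi_{q}(\Z)$ to $\Phi_{q}(A)$. By Lemma \ref{hur}(b), the fiber of $\Sigma^{-q}\Sigma^{\infty}\G^{\wedge q} \rightarrow \Phi_{q}(\Z)$ is $(q+1)$-effective, whereas $f_{q+1}\Phi_{q}(A)=0$. So the spectrum in question is that of maps $M(Y)(q) \rightarrow \Z(q) \otimes A$ in $\DM$, which is $A$.

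Now suppose that a form is trivialized over two non-empty open subsets $X_{1}$ and $X_{2}$ of $X$. Their intersection is non-empty and connected, so the transition automorphism comes from an automorphism of $A$. After correcting one trivialization by this automorphism, the two glue over $X_{1} \cup X_{2}$. We conclude by induction on the size of a trivializing cover.
\end{proof}

\begin{Prop}\label{slices}
Let $E$ be a $2$-effective spectrum such that $M(E)$ is Tate. Then every slice $s_{q}E$ is of the form $\Phi_{q}(A)$.
\end{Prop}

\begin{proof}
The functor $MU$ preserves colimits and $m$-effective objects for all $m$. By Corollary \ref{Qq}, it therefore sends $2$-effective Tate motives to Tate motives.

Fix $q \geq 2$. We prove the claim for $a$-effective spectra $E$ by descending induction on $a \geq 2$, the case $a>q$ being trivial. Let $E'$ be the fiber of $E \rightarrow UM(E)$. It is $(a+1)$-effective by Lemma \ref{hur}(b), and $M(E')$ is Tate by the first paragraph. So $s_{q}E'$ lies in the essential image of $\Phi_{q}$, and so does $s_{q}UM(E) \simeq U(s_{q}M(E))$. By Lemma \ref{ff}, this image is closed under extensions.
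\end{proof}

\section{The obstructions to cancellation}\label{3}

In this section we single out a class of spaces whose forms have an obstruction theory with values in motivic cohomology with finite coefficients. We then apply this to the classifying spaces $BGL_{n}$. Throughout, $r \geq 2$ is an integer.

\subsection{Admissible spaces}\label{3.1}

\begin{Def}
A spectrum $E$ is called $r$-admissible if it is $r$-connective and torsion, if $E \otimes \Z_{(\ell)}$ is $(r+\ell)$-effective for every prime $\ell$, and if $M(E)$ is Tate. A pointed space $W$ is called $r$-admissible if it is $r$-connective and $\Sigma^{\infty}W$ is $r$-admissible.
\end{Def}

The conditions on torsion and effectivity say that $E$ is killed by the reductions $E \mapsto E \otimes \Q$ and $E \mapsto (E/f_{r+\ell}E) \otimes \Z_{(\ell)}$. We call these the \emph{$r$-reductions}. An $r$-admissible spectrum is $(r+2)$-effective, and $(r+1)$-admissible objects are $r$-admissible.

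For a $1$-connective spectrum $E$ there is a natural tower
\[
\Sigma^{\infty}\Omega^{\infty}E \rightarrow \dots \rightarrow P_{2}E \rightarrow P_{1}E=E \rightarrow P_{0}E=0
\]
under the counit. The fiber of $P_{m}E \rightarrow P_{m-1}E$ is $D_{m}E=(E^{\wedge m})_{h\Sigma_{m}}$ and the fiber of $\Sigma^{\infty}\Omega^{\infty}E \rightarrow P_{m}E$ is $(m+1)$-connective. For ordinary spectra this is the Goodwillie tower of $\Sigma^{\infty}\Omega^{\infty}$ (cp. \cite{Ar} and \cite{AK}). To obtain it in $\cS$, we apply the ordinary tower to the sectionwise $1$-connective cover of $E$, sheafify and $\A^{1}$-localize, using (M1).

\begin{Lem}\label{loops}
Let $E$ be a $1$-connective spectrum and let $L$ be a reduction.
\begin{itemize}
\item[(a)] If $LD_{j}E=0$ for all $j>m$, then $L\Sigma^{\infty}\Omega^{\infty}E \simeq LP_{m}E$. In particular, $LE=0$ implies $L\Sigma^{\infty}\Omega^{\infty}E=0$.
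\item[(b)] If $E$ is $1$-effective and $M(E)$ is Tate, then the same holds for $\Sigma^{\infty}\Omega^{\infty}E$.
\end{itemize}
\end{Lem}

\begin{proof}
In (a), the fiber of $L\Sigma^{\infty}\Omega^{\infty}E \rightarrow LP_{j}E$ is independent of $j \geq m$ and is $(j+1)$-connective, so it is zero. In (b), the spectrum $D_{j}E$ is $j$-effective. By (a), the fiber of $\Sigma^{\infty}\Omega^{\infty}E \rightarrow P_{m}E$ is then $(m+1)$-effective for all $m \geq 0$. It remains to note that $M(P_{m}E)$ is Tate by (T).
\end{proof}

\begin{Lem}\label{fiber}
Let $E$ be a $2$-connective and $1$-effective spectrum such that $M(E)$ is Tate. Let $T \rightarrow \Omega^{\infty}E$ be a map of pointed spaces with fiber $W$, and let $C$ be the fiber of $\Sigma^{\infty}T \rightarrow \Sigma^{\infty}\Omega^{\infty}E$.
\begin{itemize}
\item[(a)] If $LC=0$ for a reduction $L$, then $L\Sigma^{\infty}W=0$.
\item[(b)] If $M(C)$ is Tate, then so is $M(\Sigma^{\infty}W)$.
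\end{itemize}
\end{Lem}

\begin{proof}
Let $G=\Omega^{\infty}\Sigma^{-1}E$. Since $\Omega^{\infty}E$ is a connected sheaf, it is the realization of the bar construction $G^{\bullet}$, and $T$ is the realization of $W \times G^{\bullet}$. Hence $C$ is the realization of a simplicial spectrum with terms $\Sigma^{\infty}W \wedge \Sigma^{\infty}(G^{n})_{+}$. Its skeletal filtration has the graded pieces
\[
\Sigma^{\infty}W \wedge B^{\wedge n}, \quad n \geq 0, \qquad \text{where } B=\Sigma\Sigma^{\infty}G.
\]
Thus there is a cofiber sequence $\Sigma^{\infty}W \rightarrow C \rightarrow C'$ in which $C'$ is built by extensions and a sequential colimit from the pieces with $n \geq 1$. The spectrum $B$ is $2$-connective. By Lemma \ref{loops}(b), it is $1$-effective and $M(B)$ is Tate.

In (a) we have $\Sigma L\Sigma^{\infty}W \simeq LC'$. If $L\Sigma^{\infty}W$ is $c$-connective, then $LC'$ is $(c+2)$-connective, and so $L\Sigma^{\infty}W$ is $(c+1)$-connective. Starting with $c=0$, we see that it is zero.

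In (b), suppose that $M(\Sigma^{\infty}W)$ is Tate in weights $<m$, which is vacuous for $m=0$. By (T), $M(C')$ is Tate in weights $<m+1$. Hence so is $M(\Sigma^{\infty}W)$.
\end{proof}

\begin{Prop}\label{iterate}
Let $W$ be an $r$-admissible space which is $n$-connective for some $n \geq r$. Then the fiber $W'$ of $W \rightarrow \Omega^{\infty}\Sigma^{\infty}W$ is $r$-admissible and $(n+1)$-connective.
\end{Prop}

\begin{proof}
The connectivity follows from (M3). Put $E=\Sigma^{\infty}W$. By Lemma \ref{loops}, both $E$ and $\Sigma^{\infty}\Omega^{\infty}E$ are killed by all $r$-reductions and have Tate motives. So we can apply Lemma \ref{fiber} with $T=W$.
\end{proof}

Let $W_{n}$ be the fiber of the canonical map $\A^{n}\setminus 0 \rightarrow K(\Z(n),2n-1)$, which corresponds to the isomorphism $M(\Sigma^{\infty}(\A^{n}\setminus 0)) \simeq \Z(n)[2n-1]$.

\begin{Prop}\label{Wn}
For $n \geq 3$, the space $W_{n}$ is $(n-1)$-admissible.
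\end{Prop}

\begin{proof}
Both $\A^{n}\setminus 0$ and $K(\Z(n),2n-1)$ are $(n-1)$-connective, and on $\pi_{n-1}$ the map is the epimorphism $\mathbf{K}^{MW}_{n} \rightarrow \mathbf{K}^{M}_{n}$ (cp. \cite{Mo2}). So $W_{n}$ is $(n-1)$-connective.

Put $E=U(\Z(n)[2n-1])$. This spectrum is $2$-connective and $n$-effective, and $M(E)$ is Tate by Corollary \ref{Qq}. Consider the maps
\[
\Sigma^{\infty}(\A^{n}\setminus 0) \xrightarrow{\alpha} \Sigma^{\infty}\Omega^{\infty}E \xrightarrow{\beta} E.
\]
All three terms have Tate motives by Lemma \ref{loops}(b). In view of Lemma \ref{fiber}, it remains to show that $L\alpha$ is an equivalence for every $(n-1)$-reduction $L$.

The map $M(\beta\alpha)$ is a section of the counit, so its cofiber is $Q_{n}[2n-1]$. This motive is killed by $L$ by Corollary \ref{Qq}. Lemma \ref{detect} shows that $L(\beta\alpha)$ is an equivalence.

It also follows that $LM(D_{m}E) \simeq L(N_{m})$, where $N_{m}=((\Z(n)[2n-1])^{\otimes m})_{h\Sigma_{m}}$. Let $m \geq 2$. As $2n-1$ is odd, transpositions act by $-1$, so $N_{m}$ vanishes after inverting $m!$. Thus it vanishes rationally and at all primes $\ell>m$. For $\ell \leq m$ we use instead that $N_{m}$ is $mn$-effective and that $mn \geq n-1+\ell$. Hence $L(N_{m})=0$ in every case. By Lemma \ref{detect} we get $LD_{m}E=0$ for $m \geq 2$, and $L\beta$ is an equivalence by Lemma \ref{loops}(a). Therefore so is $L\alpha$.
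\end{proof}

\subsection{Sections of forms of admissible spaces}\label{3.2}

For $t \in \{0,1\}$ we consider the following condition on $X$:

\begin{itemize}
\item[$V(r,t)$] $H^{p,q}(X,\Z/\ell)=0$ whenever $r+\ell \leq q<\delta$ and $p \geq q+r+t$.
\end{itemize}

By Lemma \ref{etale}(b), the condition does not change if we drop the restriction $q<\delta$. Clearly $V(r,0)$ implies $V(r,1)$. We call a morphism $g: X' \rightarrow X$ of smooth connected $k$-schemes a \emph{cohomology equivalence} if it induces isomorphisms on $H^{p,q}(-,\Z)$ for all $p$ and $q$.

\begin{Prop}\label{stable}
Let $\cE$ be a form over $X$ of an $r$-admissible spectrum $E$.
\begin{itemize}
\item[(a)] If $V(r,t)$ holds, then $\pi_{i}\cE(X)=0$ for $i \leq -t$.
\item[(b)] If $g: X' \rightarrow X$ is a cohomology equivalence, then $\cE(X) \rightarrow \cE(X')$ is an equivalence.
\end{itemize}
\end{Prop}

\begin{proof}
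The sheaf $f_{n}\cE$ is a form of $f_{n}E$, which is torsion and $r$-connective. The function fields of \'etale $X$-schemes have cohomological dimension $\leq \delta$. By Lemma \ref{small} and (M2), the restriction of $f_{n}\cE$ to the small Nisnevich site of $X$ is therefore $(r+n-\delta-1)$-connective for $n \geq 2$. By (M4), the connectivity of $f_{n}\cE(X)$ tends to infinity with $n$. The same holds over $X'$. So it suffices to prove both statements for each slice $s_{q}\cE$.

By Proposition \ref{slices} and Lemma \ref{ff}, we have $s_{q}\cE \simeq \Phi_{q}(A)|_{X}$, where $s_{q}E \simeq \Phi_{q}(A)$. Its sections over any $Y \rightarrow X$ are $R\Gamma(Y,\Z(q)) \otimes A$. This proves (b).

Since $E$ is $r$-admissible, the homology of $A$ is torsion and has no $\ell$-torsion unless $q \geq r+\ell$. Moreover, $\Omega^{q}_{\G}s_{q}E$ is the constant sheaf $A[-q]$, and it is $r$-connective by Lemma \ref{conn} and (M1). So $H_{p}(A)=0$ for $p<q+r$. Consequently $A$ is built by extensions and filtered colimits from the complexes $\Z/\ell[p]$ with $q \geq r+\ell$ and $p \geq q+r$. For these we have
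\[
\pi_{i}\Phi_{q}(\Z/\ell[p])(X)=H^{p-i,q}(X,\Z/\ell),
\]
which vanishes for $i \leq -t$. This proves (a).
\end{proof}

\begin{Thm}\label{sections}
Let $\cW$ be a form over $X$, not necessarily pointed, of an $r$-admissible space $W$.
\begin{itemize}
\item[(a)] If $V(r,1)$ holds, then $\cW(X)$ is non-empty. If $V(r,0)$ holds, then it is connected.
\item[(b)] If $g: X' \rightarrow X$ is a cohomology equivalence, then $\cW(X) \rightarrow \cW(X')$ is an equivalence.
\end{itemize}
\end{Thm}

\begin{proof}
Let $\mathbf{1}$ be the unit of $\cS(X)$ and let $\cE$ be the fiber of the augmentation $\Sigma^{\infty}\cW_{+} \rightarrow \mathbf{1}$ in $\cS(X)$. It is a form of $\Sigma^{\infty}W$. Let $\cQ$ be the fiber of $\Omega^{\infty}\Sigma^{\infty}\cW_{+} \rightarrow \Omega^{\infty}\mathbf{1}$ over the unit section. Then $\cQ(X)$ is the space of nullhomotopies of the image of the unit in $\Omega^{\infty}\Sigma\cE(X)$. It is non-empty if $\pi_{-1}\cE(X)=0$, and in that case it is equivalent to $\Omega^{\infty}\cE(X)$. By Proposition \ref{stable}, both assertions of the theorem hold for $\cQ$.

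There is a canonical map $\cW \rightarrow \cQ$. Over an open subset on which $\cW$ is trivial, it is identified with $W \rightarrow \Omega^{\infty}\Sigma^{\infty}W$. For $s \in \cQ(X)$, let $\cW_{s}$ be the fiber of this map over $s$. By (M2), $s$ is Zariski locally homotopic to the base point. So $\cW_{s}$ is a form of the space $W'$ in Proposition \ref{iterate}, which is again $r$-admissible and is more highly connective than $W$. The fiber of $\cW(X) \rightarrow \cQ(X)$ over $s$ is $\cW_{s}(X)$, and similarly over $X'$.

Now we use descending induction on the connectivity of $W$. Statement (a) holds by (M4) if $W$ is $(d+1)$-connective. If it holds for $\cQ$ and for all $\cW_{s}$, then it holds for $\cW$. For (b), we fix $m$ and show that the fibers of $\cW(X) \rightarrow \cW(X')$ are $m$-connective. By (M4), this is true if $W$ is sufficiently connective. As $\cQ(X) \simeq \cQ(X')$, each of these fibers is a fiber of some map $\cW_{s}(X) \rightarrow \cW_{s}(X')$, which gives the induction step. Since $m$ is arbitrary, (b) follows.
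\end{proof}

\subsection{Description of the image and the fibers of $\phi_{r}$}\label{3.3}

Let $BGL_{n}$ be the space given by the infinite Grassmannian with its tautological bundle $\gamma$. By the representability theorem of Morel, Schlichting and Asok-Hoyois-Wendt, $\pi_{0}\Map(X,BGL_{n}) \cong \cV_{n}(R)$ (cp. \cite[Theorem 1]{AHW}). The space $\Z \times BGL$ represents algebraic $K$-theory (cp. \cite{MV}). The complement of the zero section of $\gamma$ is a model for $BGL_{n-1}$, and there is a fiber sequence
\[
\A^{n}\setminus 0 \rightarrow BGL_{n-1} \rightarrow BGL_{n}
\]
(cp. \cite{Mo2}). By (M4), the fibers of $\Map(X,BGL_{N}) \rightarrow \Map(X,BGL)$ are therefore $(N-d)$-connective.

The cofiber of $BGL_{n-1} \rightarrow BGL_{n}$ is the Thom space of $\gamma$, and $c_{n}$ is the pullback of the Thom class. This provides a nullhomotopy of $c_{n}$ on $BGL_{n-1}$. If $F_{n}$ denotes the fiber of $c_{n}: BGL_{n} \rightarrow K(\Z(n),2n)$, we obtain a map
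\[
\rho_{n}: BGL_{n-1} \rightarrow F_{n}.
\]

\begin{Lem}\label{form}
Let $n \geq 3$. The pullback of $\rho_{n}$ along any map $X \rightarrow F_{n}$ is a form of $W_{n}$.
\end{Lem}

\begin{proof}
On fibers over the base point of $BGL_{n}$, the map $\rho_{n}$ induces a map $\A^{n}\setminus 0 \rightarrow K(\Z(n),2n-1)$. It is adjoint to the restriction of the Thom class to $\A^{n}/(\A^{n}\setminus 0)$, so it is the canonical map up to sign. Hence the fiber of $\rho_{n}$ is $W_{n}$.

It remains to see that any map $X \rightarrow F_{n}$ is Zariski locally nullhomotopic. On an affine open subset on which the associated vector bundle is trivial, the map factors through $K(\Z(n),2n-1)$. We conclude by (M2).
\end{proof}

For $n \geq r$ let $B_{n}$ be the fiber of
\[
(c_{r+1},\dots,c_{n}): BGL_{n} \rightarrow \prod_{j=r+1}^{n}K(\Z(j),2j).
\]
Thus $B_{r}=BGL_{r}$. For $n>r$, the spaces $B_{n-1}$ and $B_{n}$ are the fibers of $(c_{r+1},\dots,c_{n-1})$ on $BGL_{n-1}$ and on $F_{n}$ respectively. So there is a map $B_{n-1} \rightarrow B_{n}$ which is a base change of $\rho_{n}$. By Lemma \ref{form} and Proposition \ref{Wn}, we obtain:

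\begin{itemize}
\item[(B)] For $n>r$, the space of lifts to $B_{n-1}$ of a map $X \rightarrow B_{n}$ is the space of sections of a form of the $r$-admissible space $W_{n}$.
\end{itemize}

\begin{Thm}\label{class}
Let $r \geq 2$ and let $\xi \in K_{0}(R)$ be a class of rank $r$.
\begin{itemize}
\item[(a)] If $V(r,1)$ holds, then $\xi$ lies in the image of $\phi_{r}$ if and only if $c_{j}(\xi)=0$ for all $j>r$.
\item[(b)] If $V(r,0)$ holds and $\xi$ lies in the image of $\phi_{r}$, then $\phi_{r}^{-1}(\xi)$ is in bijection with the cokernel of $\Delta^{r}_{\xi}$. In particular, a projective module $P$ of rank $r$ is cancellative if and only if $\Delta^{r}_{[P]}$ is surjective.
\end{itemize}
\end{Thm}

\begin{proof}
Choose $N \geq \max(r,d+2)$. By (B) and Theorem \ref{sections}(a), the map
\[
\cV_{r}(R)=\pi_{0}\Map(X,B_{r}) \rightarrow \pi_{0}\Map(X,B_{N})
\]
is surjective under $V(r,1)$ and bijective under $V(r,0)$. By the choice of $N$, the components of $\Map(X,BGL_{N})$ correspond to the classes of rank $r$ in $K_{0}(R)$, and each has fundamental group $K_{1}(R)$. Now consider the fiber sequence
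\[
\Map(X,B_{N}) \rightarrow \Map(X,BGL_{N}) \rightarrow \prod_{j=r+1}^{N}\Map(X,K(\Z(j),2j)).
\]
The component of $\xi$ lies in the image of $\pi_{0}\Map(X,B_{N})$ if and only if $c_{j}(\xi)=0$ for $r<j \leq N$. As $CH^{j}(X)=0$ for $j>N$, this proves (a).

If $\xi$ lies in the image, then its preimage in $\pi_{0}\Map(X,B_{N})$ is a torsor under the cokernel of the map $K_{1}(R) \rightarrow \bigoplus_{j>r}H^{2j-1,j}(X,\Z)$ on fundamental groups at $\xi$. The loop at $\xi$ which corresponds to $u \in K_{1}(R)$ is the class $\xi+u$ on $S^{1} \times X$. By the Whitney formula, its total Chern class is
\[
c(\xi)\Big(1+\sum_{i \geq 1}\sigma\,c_{i}(u)\Big),
\]
where $\sigma$ is the generator of $H^{1}(S^{1},\Z)$. Taking the coefficient of $\sigma$, we see that the map on fundamental groups is $\Delta^{r}_{\xi}$. This proves (b).
\end{proof}

\subsection{Cancellation, splitting and freeness}\label{3.4}

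\begin{Thm}\label{main}
Let $r \geq 2$. Assume that
\begin{equation}\label{hyp}
H^{p,q}(X,\Z/\ell)=0 \quad \text{whenever } r<q<\delta,\ p \geq q+r \text{ and } \ell<q.
\end{equation}
Let $P$ be a projective $R$-module of rank $n \geq r$. Then $P$ is cancellative. Furthermore, $P$ has a free summand of rank $1$ if and only if $c_{n}(P)=0$ in $CH^{n}(X)$.
\end{Thm}

\begin{proof}
Condition (\ref{hyp}) for $r$ implies the same condition for $n$, so we may assume $n=r$. By Lemma \ref{etale}(b), the vanishing in (\ref{hyp}) also holds for $q \geq \delta$. It implies $V(r,0)$. Since $2j-1 \geq j+r$ for $j>r$, it also implies the hypothesis of Lemma \ref{chern}. Hence $\Delta^{r}_{[P]}$ is surjective, and $P$ is cancellative by Theorem \ref{class}(b).

The vanishing of $c_{r}(P)$ is clearly necessary for splitting. Assume conversely that $c_{r}(P)=0$. By cancellation, it suffices to find a projective module $Q$ with $[P]=[Q]+1$ in $K_{0}(R)$.

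Let $r \geq 3$. If $q \geq r-1+\ell$, then $q>r$ and $q>\ell$. So (\ref{hyp}) implies $V(r-1,1)$, and Theorem \ref{class}(a), applied to the class $[P]-1$ of rank $r-1$, yields $Q$.

If $r=2$, we take $Q=\det(P)$. The class $[P]-[Q]-1$ has rank $0$ and trivial Chern classes. The map $c_{j}$ is injective on $gr^{j}K_{0}(R)$ for $j \leq 2$, because then $(j-1)!=1$, and for $j>2$ by Lemma \ref{chern}. So this class is zero.
\end{proof}

\begin{Kor}\label{half}
Assume that $H^{p,q}(X,\Z/\ell)=0$ for all $p>\delta$, all $q$ and all primes $\ell \leq \delta-2$. This holds if, for these primes, the Bloch-Ogus spectral sequences of $X$ degenerate at the second page or motivic cohomology injects into \'etale cohomology. Then every projective $R$-module of positive rank $\geq \delta/2$ is cancellative, and it has a free summand of rank $1$ if and only if its top Chern class vanishes.
\end{Kor}

\begin{proof}
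The sufficient conditions follow from Lemma \ref{etale}(b) and the vanishing of \'etale cohomology above degree $\delta$. The conclusion is clear in rank $1$. For $r \geq \max(2,\delta/2)$, the groups in (\ref{hyp}) have $p \geq 2r+1>\delta$ and $\ell \leq \delta-2$, so Theorem \ref{main} applies.
\end{proof}

\begin{Rem}
Let $k$ be algebraically closed. The bound in Corollary \ref{half} is sharp. The quadric $\sum_{i=1}^{n}x_{i}y_{i}=1$ has dimension $2n-1$ and motive $\Z \oplus \Z(n)[2n-1]$, so it satisfies the hypothesis. For $n \geq 3$ it carries a non-free stably free module of rank $n-1$ (cp. \cite{Ra}), and so does its product with $\A^{1}$. The examples of \cite{MK} show that the hypothesis cannot be omitted.
\end{Rem}

\begin{Kor}\label{free}
Assume that $CH^{j}(X)=0$ for all $j>0$ and that $H^{p,q}(X,\Z/\ell)=0$ whenever $3 \leq q<\delta$, $q+2 \leq p<2q$ and $\ell<q$. Then all projective $R$-modules are free.
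\end{Kor}

\begin{proof}
The vanishing of the Chow groups gives $K_{0}(R)=\Z$ and $Pic(R)=0$. It also gives $H^{2q,q}(X,\Z/\ell)=0$ for $q>0$, so (\ref{hyp}) holds for $r=2$. Thus projective modules of rank $\geq 2$ are stably free and cancellative, and hence free.
\end{proof}

For a fourfold over an algebraically closed field, the only group in Corollary \ref{free} besides the Chow groups is $H^{5,3}(X,\Z/2) \cong H^{2}(X,\mathbf{K}^{M}_{3}/2)$. It is a quotient of $H^{2}(X,\mathbf{I}^{3})$ by \cite[Proposition 2.6]{Sy}, so we recover \cite[Corollary 3.21]{Sy} in characteristic $0$.

\begin{Thm}\label{whitehead}
Let $g: X'=Spec(R') \rightarrow X$ be a morphism of smooth connected affine $k$-schemes which induces isomorphisms on $H^{p,q}(-,\Z)$ for all $p$ and $q$. Then $g^{*}: \cV_{r}(R) \rightarrow \cV_{r}(R')$ is bijective for every $r \geq 1$.
\end{Thm}

\begin{proof}
For $r=1$ this is the assumption on $H^{2,1}$, so let $r \geq 2$. By the motivic spectral sequence (cp. \cite{L1}), $g$ induces an isomorphism on all $K$-groups. Hence $\Map(X,BGL) \rightarrow \Map(X',BGL)$ is an equivalence. For large $N$, the fibers of $\Map(X,BGL_{N}) \rightarrow \Map(X',BGL_{N})$ are therefore non-empty and connected. Since $g$ induces equivalences on $\Map(-,K(\Z(j),2j))$, the same holds with $B_{N}$ in place of $BGL_{N}$.

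For $n>r$, consider the square
\[
\begin{array}{ccc}
\Map(X,B_{n-1}) & \longrightarrow & \Map(X',B_{n-1})\\
\downarrow & & \downarrow\\
\Map(X,B_{n}) & \longrightarrow & \Map(X',B_{n}).
\end{array}
\]
By (B) and Theorem \ref{sections}(b), it induces equivalences on all vertical fibers, so it is cartesian. By descending induction on $n$, the fibers of $\Map(X,B_{r}) \rightarrow \Map(X',B_{r})$ are non-empty and connected. Hence this map is bijective on components.
\end{proof}

\begin{Kor}\label{point}
If $X$ has the motivic cohomology of $Spec(k)$, then all projective $R$-modules are free. If $M(X) \rightarrow \Z$ is an isomorphism, then for every smooth affine $k$-scheme $Y$ each vector bundle on $X \times Y$ is pulled back from a vector bundle on $Y$, which is unique up to isomorphism.
\end{Kor}

\begin{proof}
Apply Theorem \ref{whitehead} to $X \rightarrow Spec(k)$ and, over each component of $Y$, to $X \times Y \rightarrow Y$.
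\end{proof}

\begin{Rem}\label{serre}
The generalized Serre question asks whether algebraic vector bundles on topologically contractible smooth affine complex varieties are trivial (cp. \cite{AO}, and \cite{LR} for rational threefolds). Corollary \ref{point} gives a positive answer, in every dimension, for those varieties which have the motivic cohomology of a point. These include all stably $\A^{1}$-contractible ones. They also include arbitrary finite products of topologically contractible smooth affine surfaces, because such surfaces have trivial motives by \cite{As}. We make no claim that topological contractibility implies our hypothesis. Corollary \ref{free} shows that a counterexample of dimension $d$ must have either a non-zero Chow group of positive codimension, or a non-zero group $H^{p,q}(X,\Z/\ell)$ with $3 \leq q<d$, $q+2 \leq p<2q$ and $\ell<q$.
\end{Rem}

\end{document}
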